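# The bit complexity of distributed Nash equilibrium seeking

Claude

*Autonomous unpublished manuscript*

**Abstract.** Players with private costs want to find the equilibrium of a strongly monotone game with $n$ decision variables and condition number $\kappa$. We prove that reducing the distance to the equilibrium by a factor $\varepsilon$ takes $\Theta(n\kappa\log(1/\varepsilon))$ bits of communication, for $\kappa$ and $1/\varepsilon$ above absolute constants and $\kappa\ln(n/\varepsilon)\le n$. The lower bound holds for arbitrary protocols, with unlimited interaction and local computation. The same proof gives the tight bound $\Theta(n\sqrt K\log(1/\varepsilon))$ for high-accuracy two-party convex optimization with condition number $K$. It also gives $\Omega(n^2)$ bits for Lipschitz convex functions at inverse-polynomial accuracy, which settles the dependence on dimension in a 1987 problem of Tsitsiklis and Luo. The main tool is a moment inequality for linear combinations of minors of a random matrix.

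## 1. Introduction

In equilibrium seeking under partial-decision information, each player knows its own cost function and learns about the others only through messages. Bianchi and Grammatico [1] designed feedback controllers that steer such players to a generalized Nash equilibrium of a strongly monotone game. A large literature looks for schemes that converge faster or communicate less. We determine how little communication any scheme can use.

### Model

There are $N\ge2$ players. Player $i$ controls a block $z_i$ of $z\in\mathbb R^n$, and only player $i$ knows the cost $J_i(z)$. We write $|\cdot|$ for the Euclidean norm. As in [1], the pseudo-gradient $F=(\nabla_{z_i}J_i)_i$ is strongly monotone and Lipschitz:
$$\langle F(z)-F(z'),z-z'\rangle\ge|z-z'|^2,\qquad |F(z)-F(z')|\le\kappa|z-z'|.$$
Local and coupling constraints form a publicly known closed convex set $X$ that contains the starting point $0$. The variational equilibrium is the unique $z^*\in X$ with $\langle F(z^*),z-z^*\rangle\ge0$ for all $z\in X$.

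We choose the unit of length so that $|F(0)|\le2$, which implies $|z^*|\le2$. An output $\hat z$ is **$\varepsilon$-accurate** if
$$|\hat z-z^*|\le\varepsilon\max\{|z^*|,1/\kappa\}.$$
If $X=\mathbb R^n$ and $|F(0)|\ge1$, then $|z^*|\ge1/\kappa$. Accuracy then means exactly that the initial distance has been reduced by the factor $\varepsilon$.

In a **protocol**, the players broadcast bits and may use public random coins. The coins and previous bits determine who speaks next. Each message, and each player's output $\hat z_i$, is an arbitrary measurable function of what that player knows. The cost is the worst-case number of bits.

### Results

The symbols $c,C,\kappa_0,n_0$ denote positive absolute constants.

**Theorem 1 (games).**

(a) For every $X$, $\kappa\ge1$ and $\varepsilon\le1/2$, a deterministic protocol finds an $\varepsilon$-accurate point of $X$ with at most $Cn\kappa\ln(1/\varepsilon)$ bits.

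For (b) and (c), let $n\ge n_0$ and $\kappa\ge\kappa_0$, and suppose no player owns more than $2n/3$ coordinates.

(b) Let $\varepsilon\le2^{-16}$, and assume that $\kappa\ln n\le n$ or $\varepsilon\le n^{-9}$. Every protocol that is $\varepsilon$-accurate with probability at least $1-\varepsilon$ uses at least
$$c\,n\min\{n,\ \kappa\ln(1/\varepsilon)\}\quad\text{bits}.$$

(c) If $\varepsilon\le2^{-19}$ and $\kappa\ln n\le n$, then success probability $2/3$ already requires $cn\kappa$ bits.

The lower bounds hold even for quadratic costs with $X=\mathbb R^n$ and $1\le|F(0)|\le2$. They also hold if the players are split into any two coalitions owning at least $n/3$ coordinates each, and only bits exchanged between the coalitions are counted.

The cap $n^2$ is necessary up to a logarithm, since players with quadratic costs can broadcast the rounded coefficients of $F$. Section 7 gives versions for communication graphs.

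**Theorem 2 (convex optimization).** Let $n\ge n_0$. Two parties hold convex functions $f_1$ and $f_2$, and the first party outputs an approximate minimizer $\hat z$ of $f_1+f_2$.

(a) Suppose each $f_i:\mathbb R^n\to\mathbb R$ is $1$-strongly convex, has $K$-Lipschitz gradient, and satisfies $|\nabla f_i(0)|\le1$. Let $K\ge400$ and $\varepsilon\le n^{-6}$. Mean-square distance $\varepsilon^2$ from the minimizer requires $cn\min\{n,\sqrt K\ln(1/\varepsilon)\}$ bits. A deterministic protocol achieves distance $\varepsilon$ with $Cn\sqrt K\ln(1/\varepsilon)$ bits.

(b) Suppose each $f_i:[-1,1]^n\to[0,1]$ is $1$-Lipschitz in the $\ell_\infty$ norm. Expected suboptimality $n^{-12}$ requires $cn^2$ bits. Suboptimality $n^{-12}$ with probability $2/3$ requires $cn^2/\ln n$ bits.

### Previous results

*Games.* Tatarenko and Nedić [2] give consensus-based methods with $O(\kappa^2\log(1/\varepsilon))$ real-valued iterations on a fixed network, and name lower bounds as an open direction. Ren et al. [3] obtain linear convergence with quantized messages, and leave open the quantitative relation between bits and convergence rate. The lower bounds of Babichenko and Rubinstein [4] concern games without monotonicity.

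*Arbitrary protocols.* For Lipschitz convex functions, Tsitsiklis and Luo [5] proved the bounds $\Omega(n\log(1/\varepsilon))$ and $O(n^2\log(1/\varepsilon)\log(n/\varepsilon))$. They conjectured that the factor $n^2$ cannot be reduced, and Theorem 2(b) confirms this. Alistarh and Korhonen [6] extended the counting lower bound to many machines. Their upper bound grows like $K\log K$ and their lower bound does not grow with $K$. They ask for the right dependence, which Theorem 2(a) gives for two parties.

*Restricted settings.* The lower bounds of [7, 8, 9] grow with the conditioning, but assume that iterates lie in the span of local gradients or similar vectors. Quadratic or nearly quadratic lower bounds are known in three other settings:

- exact solution of linear systems, where the answer itself is that long [10];
- one-way protocols for approximate null vectors [11];
- specific oracle models [12, 13].

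Vempala's oracle bound [13] also studies determinants on product sets, with convex factors and independent rows.

To my knowledge, no earlier lower bound for arbitrary interactive protocols on these problems was polynomial in the condition number, or exceeded $O(n\log n)$ for two parties at inverse-polynomial accuracy.

### Idea of the proof

An approximate equilibrium has a short description that each player can check locally. Counting possible answers therefore cannot prove Theorem 1.

We give the two sides random unitary matrices $U$ and $V$. The equilibrium is a power series in $UV$ whose $k$-th term has weight $e^{-O(k/\kappa)}$. That term correlates with the $k$-th coefficient of the characteristic polynomial of $UV$. We show that any protocol with fewer than $cnk$ bits has correlation at most $2^{-k}$ with this coefficient.

Using moment inequalities to control large rectangles is a known technique; see [14, 15]. Ordinary hypercontractivity gives only $\Omega(n)$ here. Lemma 4 gains a factor of about $k!$ from the antisymmetry of determinants, and this gain yields $\Omega(nk)$.

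## 2. Moments of minors

A standard complex Gaussian has $\mathbb E|g|^2=1$. Throughout, $p$ is a positive integer.

**Lemma 3.** Let $H$ be a finite-dimensional complex Hilbert space, $x\in H$, and $T:\mathbb C^m\to H$ linear. For a standard complex Gaussian vector $g$,
$$\big(\mathbb E|x+Tg|^{2p}\big)^{1/p}\le|x|^2+\|T\|_F^2+(p-1)\|T\|_{\rm op}^2 .$$

*Proof.* Assume $T\ne0$ and $p\ge2$, since the other cases are equalities. Put $Y_t=x+\sqrt t\,Tg$ and $\phi(t)=\mathbb E|Y_t|^{2p}$. The heat equation, with generator $\sum_j\partial_j\bar\partial_j$, gives
$$\phi'(t)=p\|T\|_F^2\,\mathbb E|Y_t|^{2p-2}+p(p-1)\,\mathbb E\big[|Y_t|^{2p-4}|T^*Y_t|^2\big].$$
By Hölder's inequality this is at most $p\big(\|T\|_F^2+(p-1)\|T\|_{\rm op}^2\big)\phi(t)^{1-1/p}$. Integrate the resulting bound on $(\phi^{1/p})'$ over $(0,1)$. ∎

For an $m\times m$ matrix $A$, let $\Lambda^kA=(\det A_{IJ})_{|I|=|J|=k}$ be its matrix of $k\times k$ minors. The Cauchy–Binet formula says $\Lambda^k(AB)=\Lambda^kA\,\Lambda^kB$. For a complex array $Z=(Z_{IJ})$, put
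$$f_Z(A)=\sum_{|I|=|J|=k}Z_{IJ}\det A_{IJ}.$$

**Lemma 4.** If $G$ has independent standard complex Gaussian entries, then
$$\big(\mathbb E|f_Z(G)|^{2p}\big)^{1/p}\le p(p+1)\cdots(p+k-1)\,\|Z\|_F^2 .$$

*Proof.* For an alternating $\ell$-linear form $\xi$ on $\mathbb C^m$, define
$$|\xi|^2=\sum_{j_1<\dots<j_\ell}|\xi(e_{j_1},\dots,e_{j_\ell})|^2.$$
This does not depend on the orthonormal basis. Let $\iota_g\xi$ be the form obtained by inserting $g$ as the last argument. Then
$$|\iota_g\xi|\le|g|\,|\xi|,\qquad \sum_{j=1}^m|\iota_{e_j}\xi|^2=\ell\,|\xi|^2. \tag{1}$$
For the first relation, use a basis containing $g/|g|$. For the second, note that each coefficient of $\xi$ is counted $\ell$ times.

Set $\omega_0=1$ and $\omega_{\ell+1}=(p+\ell)\omega_\ell$. Let $g_1,\dots,g_m$ be the rows of $G$, and let $g_I$ list the rows with indices in $I$ in increasing order. We claim that for $0\le r\le m$ and any alternating forms $\xi_I$ of degree $|I|$, indexed by $I\subseteq[r]$,
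$$\mathbb E\Big|\sum_{I\subseteq[r]}\xi_I(g_I)\Big|^{2p}\le\Big(\sum_{I\subseteq[r]}\omega_{|I|}|\xi_I|^2\Big)^p. \tag{2}$$

The case $r=0$ is an equality. For $r\ge1$, the sum on the left equals
$$\sum_{I\subseteq[r-1]}\big(\xi_I+\iota_{g_r}\xi_{I\cup\{r\}}\big)(g_I).$$
Condition on $g_r$ and apply the induction hypothesis. The left side of (2) is then at most $\mathbb E|x+Tg_r|^{2p}$, where
$$x=(\xi_I)_{I\subseteq[r-1]},\qquad Tg=(\iota_g\xi_{I\cup\{r\}})_{I\subseteq[r-1]},$$
and the squared Hilbert norm gives component $I$ the weight $\omega_{|I|}$. By (1),
$$\|T\|_F^2+(p-1)\|T\|_{\rm op}^2\le\sum_{I\subseteq[r-1]}(|I|+p)\,\omega_{|I|}\,|\xi_{I\cup\{r\}}|^2=\sum_{I\subseteq[r-1]}\omega_{|I|+1}|\xi_{I\cup\{r\}}|^2 .$$
Lemma 3 now gives (2).

Finally take $r=m$. Let $\xi_I$ have coefficients $(Z_{IJ})_J$ when $|I|=k$, and let $\xi_I=0$ otherwise. ∎

We pass to the unitary group $\mathrm U(m)$ by coupling it with a Gaussian matrix, a device also used in [16].

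**Lemma 5.** If $U$ is Haar distributed on $\mathrm U(m)$ and $1\le k\le p\le m/40$, then
$$\big(\mathbb E|f_Z(U)|^{2p}\big)^{1/(2p)}\le2^{-k}\|Z\|_F .$$

*Proof.* In the polar decomposition $G=UP$, the factor $U$ is Haar distributed and independent of $P=(G^*G)^{1/2}$. The law of $P$ is invariant under conjugation by diagonal unitaries and by permutation matrices. Hence $\mathbb E\Lambda^kP$ is a multiple $\gamma$ of the identity, and
$$\mathbb E[f_Z(G)\mid U]=\gamma f_Z(U).$$

The arithmetic–geometric mean inequality and Jensen's inequality give
$$\gamma=\binom mk^{-1}\mathbb E\operatorname{tr}\Lambda^kP\ge\mathbb E(\det P)^{k/m}\ge\exp\Big(\frac k{2m}\,\mathbb E\ln|\det G|^2\Big).$$
By Gram–Schmidt, $|\det G|^2$ is distributed as $\prod_{i=1}^m\Gamma_i$, where $\Gamma_i$ is a sum of $i$ standard exponential variables. Concavity of the logarithm gives $\mathbb E\ln\Gamma_i\ge\ln i+\mathbb E\ln\Gamma_1\ge\ln i-0.58$. Since $\ln m!\ge m\ln m-m$ and $e^{1.58}<5$, we get $\gamma^2\ge(m/5)^k$.

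The conditional Jensen inequality and Lemma 4 now yield
$$\big(\mathbb E|f_Z(U)|^{2p}\big)^{1/p}\le\Big(\frac{5(p+k)}m\Big)^k\|Z\|_F^2\le4^{-k}\|Z\|_F^2 .\qquad∎$$

## 3. A function that short protocols cannot correlate with

Let $U,V$ be independent and Haar distributed on $\mathrm U(m)$. Put $\chi_k(W)=\operatorname{tr}\Lambda^kW$, the $k$-th elementary symmetric polynomial of the eigenvalues of $W$.

Call a measurable function $\varphi(U,V)$ **$M$-rectangular** if $\mathrm U(m)^2$ can be partitioned into at most $M$ measurable rectangles $\mathcal A\times\mathcal B$, on each of which $\varphi$ depends only on $U$.

If Alice holds $U$ and Bob holds $V$, the inputs that produce a given transcript form a rectangle. So, for fixed coins, Alice's output in an $S$-bit protocol is $2^S$-rectangular.

**Proposition 6.** Let $1\le k\le p\le m/40$. If $\varphi$ is $M$-rectangular and $|\varphi|\le1$, then
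$$\big|\mathbb E[\varphi(U,V)\,\chi_k(UV)]\big|\le M^{1/(2p)}\,4^{-k}.$$

*Proof.* Consider one rectangle $\mathcal A\times\mathcal B$, whose sides have measures $\alpha$ and $\beta$. Write $\varphi=\psi(U)$ on it, and put
$$A=\mathbb E[1_{\mathcal A}(U)\psi(U)\Lambda^kU],\qquad B=\mathbb E[1_{\mathcal B}(V)\Lambda^kV].$$
By Cauchy–Binet and independence, the rectangle contributes $\operatorname{tr}(AB)$. By Hölder's inequality and Lemma 5,
$$\|A\|_F=\sup_{\|Z\|_F=1}\big|\mathbb E[1_{\mathcal A}\psi f_Z]\big|\le\alpha^{1-1/(2p)}2^{-k}.$$
The same bound holds for $B$ with $\beta$ in place of $\alpha$. Thus $|\operatorname{tr}(AB)|\le(\alpha\beta)^{1-1/(2p)}4^{-k}$.

The measures $\alpha\beta$ of the rectangles sum to $1$. By concavity, $\sum(\alpha\beta)^{1-1/(2p)}\le M^{1/(2p)}$. ∎

## 4. The hard game

Split the players into two coalitions, Alice and Bob, each owning at least $n/3$ coordinates. This is possible when no player owns more than $2n/3$. If some player owns at least $n/3$, take that player alone. Otherwise add players until their total first reaches $n/3$.

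Let $m=\lfloor n/6\rfloor$. Regard $2m$ of Alice's coordinates as $x\in\mathbb C^m$ and $2m$ of Bob's as $y\in\mathbb C^m$. Call the remaining coordinates $\zeta$. Put $q=(\kappa-1)/(\kappa+1)$. The members of the two coalitions have the respective costs
$$J_A=\frac{|x-qUy-(1-q)e_1|^2}{2(1-q)}+\frac{|\zeta|^2}2,\qquad J_B=\frac{|y-qVx|^2}{2(1-q)}+\frac{|\zeta|^2}2 .$$
The pseudo-gradient is
$$F(x,y,\zeta)=\Big(\frac{x-qUy}{1-q}-e_1,\ \frac{y-qVx}{1-q},\ \zeta\Big).$$

Since $(x,y)\mapsto(Uy,Vx)$ is an isometry, $F$ is $1$-strongly monotone and Lipschitz with constant $(1+q)/(1-q)=\kappa$. Also $|F(0)|=1$, so $|z^*|\le1$. Solving $F=0$ gives $x^*=(1-q)(I-q^2UV)^{-1}e_1$. The first coordinate of $x^*$ is
$$h(U,V)=(1-q)\sum_{j\ge0}q^{2j}\big((UV)^j\big)_{11}.$$
Estimating this one number is already hard.

**Proposition 7.** Let $n\ge n_0$, $20\le\kappa\le n$ and $\delta\le n^{-4}$. Let $\hat h$ be a randomized estimator that is $M$-rectangular for each value of its coins. If $\mathbb E|\hat h-h|^2\le\delta^2$, with the expectation over $U,V$ and the coins, then
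$$\log_2M\ge c\,n\min\{n,\ \kappa\ln(1/\delta)\}.$$

*Proof.* The matrix $W=UV$ is Haar distributed. We use two classical facts [17]:

- The Schur polynomials $s_\lambda$ of the eigenvalues of $W$, for partitions $\lambda$ with at most $m$ parts, are orthonormal.
- For $1\le k\le m$, we have $\operatorname{tr}W^k=\sum_{r=0}^{k-1}(-1)^rs_{(k-r,1^r)}(W)$, and $s_{(1^k)}=\chi_k$.

Hence $\mathbb E|\chi_k|^2=1$ and $\mathbb E[\overline{\operatorname{tr}W^k}\,\chi_k]=(-1)^{k-1}$. For $j\ne k$ we have $\mathbb E[\overline{\operatorname{tr}W^j}\,\chi_k]=0$, by invariance under $W\mapsto e^{i\theta}W$. Invariance under conjugation by permutation matrices lets us replace $(W^j)_{11}$ by $\operatorname{tr}W^j/m$. Therefore
$$\big|\mathbb E[\bar h\,\chi_k(W)]\big|=\frac{(1-q)q^{2k}}m=\frac{2q^{2k}}{(\kappa+1)m}\ge\frac{2q^{2k}}{n^2}. \tag{3}$$

Choose
$$p=\lfloor m/40\rfloor,\qquad k=\min\big\{p,\ \lfloor(\kappa/10)\ln(1/\delta)\rfloor\big\}.$$
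Since $(\kappa/10)\ln(1/\delta)\ge8\ln n$, we have $k\ge4\log_2n$ for large $n$. Also $\ln(1/q^2)\le4/(\kappa-1)\le5/\kappa$, so
$$q^{2k}\ge e^{-5k/\kappa}\ge\max\{\sqrt\delta,\ 2^{-k}\}.$$
In particular, $\delta\le n^{-2}\sqrt\delta\le n^{-2}q^{2k}$.

Project $\hat h$ onto the unit disc. This does not increase its error, because $|h|\le1$. Apply Proposition 6 to its complex conjugate and average over the coins. Together with (3) and Cauchy–Schwarz, this gives
$$M^{1/(2p)}4^{-k}\ge\big|\mathbb E[\overline{\hat h}\,\chi_k]\big|\ge2n^{-2}q^{2k}-\delta\ge n^{-2}2^{-k}.$$
Thus $\log_2M\ge2p(k-2\log_2n)\ge pk$. ∎

## 5. Proof of Theorem 1(b) and (c)

Let $\mathcal P$ be a protocol as in (b) in which the coalitions exchange at most $S$ bits.

**Case $\varepsilon\le n^{-9}$.** Run $\mathcal P$ on the hard game with parameter $\min\{\kappa,n\}$. Project Alice's first complex coordinate onto the unit disc. Its mean-square error is at most $\varepsilon^2+4\varepsilon\le\varepsilon^{8/9}$. Proposition 7 with $\delta=\varepsilon^{4/9}$ proves the claim.

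**Case $n^{-9}<\varepsilon\le2^{-16}$ and $\kappa\ln n\le n$.** We call $\mathcal P$ repeatedly to solve the hard game to high accuracy. Put $\tau=n^{-5}$.

*One call.* Let $v$ be a public point, and let $D=|v-z^*|$. Each coalition announces the squared norm of its part of $F(v)$ to within $\tau^2/100$. Let $\nu^2\ge0$ be the sum of the announcements. If $\nu\le\tau$, stop and output $v$. In that case $D\le|F(v)|\le2\tau$.

Otherwise put $\lambda=2\nu/3$, so that $1\le|F(v)|/\lambda\le2$. The quadratic game with costs $J_i(v+\lambda\,\cdot)/\lambda^2$ is a valid input for $\mathcal P$. Its equilibrium $(z^*-v)/\lambda$ has norm in $[1/\kappa,2]$.

Run $\mathcal P$ on this game with fresh coins. Each coalition projects its output onto the ball of radius $2$ and announces it to within $\varepsilon/(2\kappa)$. With a net of the ball, this costs $O(n\ln(\kappa/\varepsilon))$ bits. Multiplying by $\lambda$ gives a public vector $u$ that satisfies
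$$|v+u-z^*|\le2\varepsilon D \tag{4}$$
with probability at least $1-\varepsilon$.

*Controlling failures.* Put $a=\varepsilon^{-1/16}\in[2,n]$. Keep a public radius $\rho$, and start from $v=0$, $\rho=1$. After each call:

- if $|u|\le2a\rho$, accept the step and replace $(v,\rho)$ by $(v+u,\rho/a)$;
- otherwise, reject it and replace $(v,\rho)$ by $(v,a\rho)$.

Let $\Psi=\max\{\rho,D^2/\rho\}$. Then $\Psi\ge D$, and initially $\Psi=1$. Let $\Psi'$ be its next value.

- If (4) holds and the step is accepted, then $\Psi'\le\max\{\rho/a,\ 4\varepsilon^2aD^2/\rho\}\le\Psi/a$.
- If (4) holds and the step is rejected, then $D\ge|u|/2>a\rho$. Hence $\Psi'=D^2/(a\rho)=\Psi/a$.
- Whether or not (4) holds, rejection gives $\Psi'\le a\Psi$, and acceptance gives $\Psi'\le a(D+2a\rho)^2/\rho\le10a^3\Psi$.

Set $\Psi=0$ once the procedure has stopped. Conditionally on the past,
$$\mathbb E\,\Psi'^2\le(a^{-2}+100a^6\varepsilon)\Psi^2\le\Psi^2/a .$$
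After at most $R=\lceil10\ln n/\ln a\rceil\le176\ln n/\ln(1/\varepsilon)$ calls, we therefore have
$$\mathbb E|v-z^*|^2\le n^{-10}+4\tau^2\le n^{-8}.$$

Throughout, $|v|\le2Ra^{R+1}=n^{O(1)}$, so each norm announcement takes $O(\ln n)$ bits. Proposition 7 with $\delta=n^{-4}$ gives
$$R\,\big(S+Cn\ln(\kappa/\varepsilon)\big)\ge c\,n\kappa\ln n .$$
Hence
$$S\ge n\ln(1/\varepsilon)\,\big(c\kappa/176-C(1+\ln\kappa)\big).$$
For $\kappa\ge\kappa_0$, this proves (b).

**Part (c).** We may take $\varepsilon=2^{-19}$. Run the protocol a sufficiently large constant number of times, and announce each output to within $\varepsilon/\kappa$ as above. With probability at least $1-2^{-16}$, a strict majority of the announced points lie within $2\varepsilon|z^*|$ of $z^*$.

Among balls centered at announced points and containing a strict majority of them, choose a smallest one. Its radius is at most $4\varepsilon|z^*|$, and it contains one of the good points. Its center is therefore $6\varepsilon$-accurate, and $6\varepsilon\le2^{-16}$. The total cost is $O(S+n\ln\kappa)$. Part (b) gives $S\ge cn\kappa$, after increasing $\kappa_0$. ∎

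## 6. Proof of Theorem 1(a)

The algorithm combines extrapolation from the past [18], a forward–backward–forward step [19], and differential quantization with error compensation (compare [20]). All gradients are evaluated at a common public point. This makes constant relative precision sufficient.

Put $\eta=1/(32\kappa)$. The public state consists of $v^t\in\mathbb R^n$, the feasible point $w^t=\operatorname{proj}_X(v^t)$, and a vector $s^t$ of positive scales. Each player privately stores its block of a vector $z^t$. Start from $v^0=z^0=0$ and $s_j^0=1/(\kappa\sqrt n)$. Iteration $t$ has three steps.

1. Each player computes its own block of
$$g^t=\eta F(w^t)+v^t-w^t,\qquad z^{t+1}=z^t-g^t,\qquad d^t=z^{t+1}-\eta F(w^t)-v^t .$$
2. The owner of coordinate $j$ finds the least integer $i\ge0$ with $2^{i-1}s_j^t\ge|d_j^t|$, and sets $s_j^{t+1}=2^{i-1}s_j^t$. It rounds $d_j^t$ to the nearest multiple $\hat d_j^t$ of $s_j^{t+1}/16$. It broadcasts $i$ in unary, using $i+1$ bits. It then broadcasts the multiple, which takes one of $33$ values, using $6$ bits.
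3. Everyone sets $v^{t+1}=v^t+\hat d^t$.

**Convergence.** Put $D_t=|z^t-z^*|^2$, $\sigma_t=|s^t|^2$ and
$$r^t=w^t-z^{t+1}=v^t-z^t+\eta F(w^t).$$
Direct substitution gives
$$d^t=-r^t-g^t,\qquad r^{t+1}=(\hat d^t-d^t)+\eta\big(F(w^{t+1})-F(w^t)\big).$$
We have $|\hat d^t-d^t|\le|s^{t+1}|/32$ and $|w^{t+1}-w^t|\le|\hat d^t|\le|s^{t+1}|$. Also $|r^0|=\eta|F(0)|\le|s^0|/16$. Hence $|r^t|^2\le\sigma_t/256$ for all $t$.

Since $s_j^{t+1}\le\max\{s_j^t/2,\ 2|d_j^t|\}$,
$$\sigma_{t+1}\le\tfrac14\sigma_t+4|d^t|^2\le\tfrac9{32}\sigma_t+8|g^t|^2. \tag{5}$$

The vector $v^t-w^t$ lies in the normal cone of $X$ at $w^t$. Strong monotonicity and the definition of $z^*$ then give $\langle g^t,w^t-z^*\rangle\ge\eta|w^t-z^*|^2$. Now expand
$$D_t=D_{t+1}+2\langle g^t,w^t-z^*\rangle-2\langle g^t,r^t\rangle+|g^t|^2 .$$
Use $2|w^t-z^*|^2\ge D_{t+1}-2|r^t|^2$ and $2\langle g^t,r^t\rangle\le\frac12|g^t|^2+2|r^t|^2$. This gives
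$$(1+\eta)D_{t+1}+\tfrac12|g^t|^2\le D_t+3|r^t|^2\le D_t+\tfrac3{256}\sigma_t. \tag{6}$$
Adding $1/16$ of (5) to (6) yields
$$(1+\eta)D_{t+1}+\tfrac1{16}\sigma_{t+1}\le D_t+\tfrac1{32}\sigma_t .$$
So $\Phi_t=D_t+\sigma_t/32$ satisfies $\Phi_{t+1}\le\Phi_t/(1+\eta)$.

Let $\Delta=\max\{|z^*|,1/\kappa\}\le2$. Then $\Phi_0\le2\Delta^2$, and
$$|w^T-z^*|\le\sqrt{D_{T+1}}+|r^T|\le2\sqrt{\Phi_T}\le3\Delta(1+\eta)^{-T/2}.$$
Thus $w^T$ is $\varepsilon$-accurate for $T=\lceil128\kappa\ln(3/\varepsilon)\rceil$.

**Cost.** At iteration $t$, coordinate $j$ uses $i+7=8+\log_2(s_j^{t+1}/s_j^t)$ bits. The logarithms telescope. We have $\sigma_0=\kappa^{-2}$ and $\sigma_T\le32\Phi_0\le256$. By concavity of the logarithm, the total is at most
$$8nT+\tfrac n2\log_2(\sigma_T/\sigma_0)\le8nT+n\log_2(16\kappa).\qquad∎$$

## 7. Networks and convex optimization

### Networks

Suppose the players communicate over a graph, as in [1].

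Consider a cut with at least $n/3$ coordinates on each side, whose links carry a fixed total of $\beta$ bits per round. Under the hypotheses of Theorem 1(b), every scheme needs at least
$$c\,n\min\{n,\kappa\ln(1/\varepsilon)\}/\beta$$
rounds. This covers every digital implementation of a feedback controller, whatever the agents' individual dynamics, because each side can simulate its own agents.

We can also count the total traffic. Here each player runs a sequential program that sends bits and waits for bits. On each link, the coins and the bits already exchanged there determine who speaks next, or that the link is closed.

**Corollary 8.** On every connected graph, $CNn\kappa\ln(1/\varepsilon)$ bits of total traffic suffice. Conversely, let $n\ge n_0$, $\kappa\ge20$ and $\varepsilon\le n^{-9}$. On a path whose two end players own at least $n/3$ coordinates each, $\varepsilon$-accuracy with probability $1-\varepsilon$ requires $cNn\min\{n,\kappa\ln(1/\varepsilon)\}$ bits.

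*Proof.* For the upper bound, relay the broadcasts of Section 6 along a spanning tree.

For the lower bound, use the hard game with parameter $\min\{\kappa,n\}$. The first player holds $x$ and $U$, the last holds $y$ and $V$, and all others have cost $|\zeta|^2/2$. Let $B$ be the worst-case traffic, and fix the coins.

Label each input by the first link, counted from player 1, that carries at most $B/(N-1)$ bits, together with the transcript on that link. There are at most $N2^{B/(N-1)}$ labels. The inputs with a given transcript on a given link form a rectangle. Within it, everything on player 1's side is determined by $U$, including the traffic on earlier links. So each label class is a rectangle on which player 1's output depends only on $U$.

Apply Proposition 7 as in the first case of Section 5, and use $N\le n$. ∎

### Proof of Theorem 2

**(a), lower bound.** Use the notation of Section 4 with $\kappa=\min\{\sqrt K,n\}$. Put $b=(1-q)e_1/(2\kappa)$ and $Q=\frac{1+q^2}4(|x|^2+|y|^2)$. Define
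$$f_1=\frac2{(1-q)^2}\Big(Q-q\operatorname{Re}\langle x,Uy\rangle-\operatorname{Re}\langle b,x-qUy\rangle\Big)+\frac{|\zeta|^2}2,$$
$$f_2=\frac2{(1-q)^2}\Big(Q-q\operatorname{Re}\langle y,Vx\rangle\Big)+\frac{|\zeta|^2}2 .$$
Each Hessian has eigenvalues $(1\pm q)^2/(1-q)^2$, which equal $1$ and $\kappa^2\le K$. Also $\nabla f_2(0)=0$ and $|\nabla f_1(0)|\le(\kappa+1)/(\sqrt2\kappa)\le1$. Up to an additive constant,
$$f_1+f_2=\frac{|x-qUy-b|^2+|y-qVx|^2}{(1-q)^2}+|\zeta|^2 .$$
The minimizer is $z^*/(2\kappa)$. The protocol therefore estimates $h$ with root-mean-square error at most $2\kappa\varepsilon\le\varepsilon^{2/3}\le n^{-4}$. Apply Proposition 7 with $\delta=\varepsilon^{2/3}$.

**(a), upper bound.** Put $\kappa=\sqrt K$ and $R_i=2\operatorname{prox}_{f_i/\kappa}-\operatorname{id}$. For a $1$-strongly convex function with $\kappa^2$-Lipschitz gradient, this map is Lipschitz with constant $q=(\kappa-1)/(\kappa+1)$ [21, Theorem 1]. Consider the two-player game on $\mathbb R^n\times\mathbb R^n$ with costs
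$$J_1=\frac{|x-R_1(y)|^2}{2(1-q)},\qquad J_2=\frac{|y-R_2(x)|^2}{2(1-q)}.$$
Its pseudo-gradient is $1$-strongly monotone and $\kappa$-Lipschitz. Since $|R_i(0)|\le2|\nabla f_i(0)|/\kappa$, we have $|F(0)|\le\sqrt2(\kappa+1)/\kappa\le2$.

At the equilibrium, the point $v=(x+y)/2$ equals both $\operatorname{prox}_{f_1/\kappa}(y)$ and $\operatorname{prox}_{f_2/\kappa}(x)$. Hence
$$\nabla f_1(v)+\nabla f_2(v)=\kappa(y-v)+\kappa(x-v)=0,$$
so $v$ is the minimizer. Apply Theorem 1(a) with accuracy $\varepsilon/2$, and average the two blocks of its public output.

**(b).** Use the notation of Section 4 with $\kappa=n$, and put
$$f_1=\frac{|x-qUy-(1-q)e_1|^2}{10n},\qquad f_2=\frac{|y-qVx|^2}{10n}.$$
On the cube, both residual vectors have norm at most $3\sqrt n$. So the functions take values in $[0,1]$, and their gradients have $\ell_1$ norm at most $1$.

The sum vanishes at $z^*$, which lies in the cube. Since $1-q\ge1/n$, strong monotonicity of $F$ gives
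$$|x_1-h|^2\le10n^3(f_1+f_2).$$
Expected suboptimality $n^{-12}$ thus gives mean-square error at most $n^{-8}$. Proposition 7 yields $cn^2$ bits.

For success probability $2/3$, repeat the protocol $O(\ln n)$ times. Take medians of the real and imaginary parts of $x_1$, and project onto the unit disc. The squared error is at most $20n^{-9}$, except with probability $n^{-9}$. The mean-square error is again at most $n^{-8}$, so each run needs $cn^2/\ln n$ bits. ∎

## 8. What remains open

The lower bounds apply to games with private constraints, such as those in [1], since these include unconstrained games. The matching upper bound assumes that $X$ is public and that $\kappa$ is known. For a fixed failure probability and $\varepsilon\to0$, we prove $\Omega(n\kappa)$ but not the additional factor $\log(1/\varepsilon)$. For Lipschitz convex optimization, logarithmic factors still separate Theorem 2(b) from the upper bound in [5].
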